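\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{de}[theo]{Definition}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{defintro}{Definition}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\Lam}{\mathcal{L}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Embeddings of the Torelli subgroup of $\Out(F_N)$\\ come from finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

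\begin{abstract}
Let $N\ge 5$, and let $M\ge 2$ be arbitrary. We prove that every injective homomorphism from the Torelli subgroup $\mathrm{IA}_N\subseteq\Out(F_N)$ to $\Out(F_M)$ is induced by an identification of $F_M$ with a finite-index subgroup of $F_N$. The same holds for finite-index subgroups of $\Out(F_N)$, for the terms of the Andreadakis--Johnson filtration, and for every normal subgroup with a nontrivial element supported on a free factor of rank less than $N/2$. For the first three families, the case $M=N$ is due to Farb--Handel and Hensel--Horbez--Wade.

It follows that $\Out(F_N)$ virtually embeds in $\Out(F_M)$ if and only if $N-1$ divides $M-1$. If $\Out(F_N)$ itself embeds and $M\neq N$, then $M$ is at least exponential in $N$.
\end{abstract}

\section*{Introduction}

Our starting point is a question of Bridson and Vogtmann \cite[Question~20]{BV1}.

\begin{question}
For which values of $M$ does $\Out(F_N)$ embed in $\Out(F_M)$?
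\end{question}

One can ask the same about finite-index subgroups of $\Out(F_N)$, or about the Torelli subgroup $\mathrm{IA}_N=\ker(\Out(F_N)\to\mathrm{GL}_N(\mathbb{Z}))$, and one can ask for a list of all the embeddings. The known examples \cite{BP,ALS,BV2} are obtained by lifting homotopy equivalences of a graph to a finite cover. The aim of this paper is to show that for $N\ge 5$ there are no others.

\begin{defintro}[Induced by a finite cover]
Let $\Gamma\subseteq\Out(F_N)$. A homomorphism $f:\Gamma\to\Out(F_M)$ is \emph{induced by a finite cover} if there is an injective homomorphism $\iota:F_M\to F_N$, with image of finite index, such that for every $\gamma\in\Gamma$ and every representative $\psi$ of $f(\gamma)$, some representative $\phi$ of $\gamma$ satisfies $\phi\circ\iota=\iota\circ\psi$.
\end{defintro}

If the index is $d$, then $M-1=d(N-1)$. When $M=N$, the definition says that $f$ is conjugation by an element of $\Out(F_N)$.

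Earlier work falls into two groups. The first deals with $M=N$. Farb and Handel \cite{FH} showed that for $N\geq 4$, injections of finite-index subgroups are conjugations. After Horbez and Wade \cite{HW} had computed the abstract commensurator of $\mathrm{IA}_N$ and of related subgroups, Hensel, Horbez and Wade \cite{HHW} extended the Farb--Handel theorem to all \emph{twist-rich} subgroups, among them $\mathrm{IA}_N$. Their proof uses that these subgroups contain a direct product of as many nonabelian free groups as the target allows. This fails once $M>N$.

The second group deals with $M\neq N$ and with the whole of $\Out(F_N)$. Improving on Khramtsov \cite{Khr} and Bridson--Vogtmann \cite{BV2}, Kielak \cite{Kie} showed that there is no embedding when $N\ge 6$ and $M<\binom{N}{2}$. These results use torsion, so they do not pass to finite-index subgroups. Indeed $\Out(F_N)$ virtually embeds in $\Out(F_{d(N-1)+1})$ for every $d\geq 1$ \cite[Proposition~2.5]{BV2}.

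A \emph{twist} is an element of $\Out(F_N)$ which, for some basis $x_1,\dots,x_N$, has a representative that fixes $x_1,\dots,x_{N-1}$ and sends $x_N$ to $wx_N$, where $1\neq w\in\langle x_1,\dots,x_{N-1}\rangle$. It has \emph{rank at most $k$} if one can take $w\in\langle x_1,\dots,x_k\rangle$.

\begin{defintro}[$k$-twisting subgroups]
A subgroup $\Gamma\subseteq\Out(F_N)$ is \emph{$k$-twisting} if there is a twist $D$ of rank at most $k$ such that every conjugate of $D$ in $\Out(F_N)$ has a nontrivial power in $\Gamma$.
\end{defintro}

This property passes to finite-index subgroups and to overgroups. Here is our main result.

\begin{theointro}\label{theo:main}
Let $k\ge 2$, $N\ge 2k+1$ and $M\ge 2$, and let $\Gamma\subseteq\Out(F_N)$ be $k$-twisting. Then every injective homomorphism $\Gamma\to\Out(F_M)$ is induced by a finite cover. So is, more generally, every homomorphism whose kernel contains no twist.
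\end{theointro}

The case $k=2$ covers the three families of examples in \cite{HHW}.

\begin{corintro}\label{cor:examples}
Let $N\ge 5$ and $M\geq 2$. Let $\Gamma\subseteq\Out(F_N)$ be a subgroup which has finite index, or contains a finite-index subgroup of a term of the Andreadakis--Johnson filtration, or contains a power of every linearly growing outer automorphism. Then every injective homomorphism $\Gamma\to\Out(F_M)$ is induced by a finite cover. Some finite-index subgroup of $\Gamma$ embeds in $\Out(F_M)$ if and only if $N-1$ divides $M-1$.
\end{corintro}

Larger values of $k$ give a statement in the spirit of the theorem of Brendle and Margalit \cite{BM} on normal subgroups of mapping class groups. Say that an element of $\Out(F_N)$ is \emph{supported} on a free factor $C$ if it has a representative that preserves $C$ and is the identity on a complementary factor.

\begin{corintro}\label{cor:normal}
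Let $N\ge 5$, and let $\Gamma$ be a normal subgroup of $\Out(F_N)$ with a nontrivial element supported on a free factor of rank less than $N/2$. Then every injective homomorphism $\Gamma\to\Out(F_M)$ is induced by a finite cover. The group $\Gamma$ is co-Hopfian, and the natural maps from $\Out(F_N)$ to $\Aut(\Gamma)$ and to the abstract commensurator $\Comm(\Gamma)$ are isomorphisms.
\end{corintro}

Finally, the opening question reduces to one about finite permutation representations.

\begin{corintro}\label{cor:full}
Let $N\ge 5$. Then $\Out(F_N)$ embeds in $\Out(F_M)$ if and only if $M=d(N-1)+1$, where $d$ is the size of a finite $\Aut(F_N)$-set on which $\Inn(F_N)$ acts transitively. There is a constant $c>1$ such that for all large $N$, this forces $M=N$ or $M\ge c^N$.
\end{corintro}

For even $N$ there is an embedding with $M=2^N(N-1)+1$ \cite{BV2}, so exponential growth is the right order for even $N$.

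Two limitations should be pointed out. Our argument needs $N>2k$, and we leave open the case of larger targets when $N=3$ or $N=4$. Also, the definition of a twist-rich subgroup does not ask for powers of all conjugates of a single twist. So Theorem~\ref{theo:main} does not formally contain the main theorem of \cite{HHW}.

\paragraph*{On the proof.}
As in \cite{HW,HHW}, where the idea is credited to Bridson, we work with the direct products of free groups formed by twists. Maximality of these products is replaced by a relation among them. Write $F_N=B\ast F$. Each oriented edge $e$ of a Cayley tree of $F$ determines a group of twists by elements of $B$, and the twist at $e$ is the product of the twists at the edges that follow $e$. Conjugation in $\Gamma$ moves these edges around with no invariant measure. So a superadditive invariant of the images under $f$ has to vanish, and a monotone one has to be constant.

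We use this three times. It rules out exponential growth in the images of twists, and then superlinear growth. At that point twists are sent to twists about a canonical free splitting of $F_M$. The third use shows that the homomorphisms describing these twists form a set $Z(B)$ which does not depend on $e$. This set turns out to carry commuting free actions of $F_M$ and $F_N$, the second one transitive, and these produce $\iota$.

\paragraph*{Structure of the paper.}
Section~\ref{sec:background} collects facts on growth and fixed subgroups. Section~\ref{sec:trees} constructs the canonical splittings. Section~\ref{sec:twists} shows that twists are sent to multitwists and defines $Z(B)$. Section~\ref{sec:gluing} studies the action of $F_N$ on this set, and Section~\ref{sec:conclusion} completes the proofs.

\section{Background}\label{sec:background}

\emph{We recall two results of Bestvina, Feighn and Handel, and derive from them two invariants that behave well on products of commuting elements.}

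\subsection{Free groups and free splittings}

Throughout, $C$ is a nontrivial finitely generated free group and $\ad_a(x)=axa^{-1}$. For a group $K$, we write $K^n$ for the subgroup generated by $n$-th powers and $K^{(m)}$ for the $m$-th derived subgroup. Roots in $C$ are unique. A nonabelian subgroup of $C$ has trivial centralizer and no finite orbit in $\partial C$. If its limit set is all of $\partial C$, then so is that of each of its nontrivial normal subgroups, and the pairs $(u^{-\infty},u^{+\infty})$ of endpoints of its elements are dense in $\partial C\times\partial C$.

A \emph{free splitting} of $C$ is a minimal action on a simplicial tree, without inversions and with trivial edge stabilizers. We allow vertices of valence two, and we allow the tree to be a point. The stabilizer of a vertex $v$ is denoted by $G_v$. Each edge cuts $\partial C$ into two nonempty clopen sets, called \emph{half-spaces}.

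\subsection{Attracting laminations}

For $\phi\in\Out(C)$, let $\Lam(\phi)$ be the set of attracting laminations of $\phi$ and of $\phi^{-1}$ \cite[Section~3]{BFH1}. This set is natural under conjugation, is unchanged by passing to a power, and is empty if and only if $\phi$ is polynomially growing. Its size is at most a constant $n_0$ depending only on $\rk(C)$ (see \cite{Lev2}). For each attracting lamination $\Lambda$, there is a homomorphism $\PF_\Lambda$ from the stabilizer of $\Lambda$ to $\mathbb{Z}$ such that $\PF_\Lambda(\psi)\neq 0$ if and only if $\Lambda\in\Lam(\psi)$ \cite[Corollary~3.3.1]{BFH1}.

\begin{lemma}\label{lemma:laminations}
\begin{enumerate}
\item A product of commuting polynomially growing elements of $\Out(C)$ is polynomially growing.
\item Let $\rho_1,\dots,\rho_r:K\to\Out(C)$ be homomorphisms whose images pairwise commute. Let $n=n_0!$, $w\in[K^n,K^n]$ and $\phi_i=\rho_i(w)$. Then $|\Lam(\phi_1\cdots\phi_r)|\ge\sum_i|\Lam(\phi_i)|$.
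\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose the product has an attracting lamination $\Lambda$. Each factor has a power that fixes $\Lambda$ and lies in the kernel of $\PF_\Lambda$. So does the product, a contradiction.

(2) Let $\Lambda\in\Lam(\phi_i)$ and $j\neq i$. The group $\rho_j(K)$ permutes $\Lam(\phi_i)$, so $\rho_j(K^n)$ fixes $\Lambda$ and $\PF_\Lambda(\phi_j)=0$. Hence $\Lambda\notin\Lam(\phi_j)$. Moreover $\PF_\Lambda((\phi_1\cdots\phi_r)^n)=\PF_\Lambda(\phi_i^n)\ne 0$, so $\Lambda\in\Lam(\phi_1\cdots\phi_r)$.
\end{proof}

\subsection{Kolchin subgroups}

Call a subgroup of $\Out(C)$ \emph{Kolchin} if it acts trivially on $H_1(C;\mathbb{Z}/3\mathbb{Z})$ and all its elements are polynomially growing. This property is inherited by the restriction to an invariant free factor.

\begin{prop}\label{prop:kolchin}
If $\rk(C)\ge 2$, then every Kolchin subgroup $H\subseteq\Out(C)$ preserves a one-edge free splitting and acts trivially on its quotient graph.
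\end{prop}

\begin{proof}
For finitely generated $H$, an invariant one-edge splitting is given by the Kolchin theorem \cite[Theorem~1.1]{BFH2}. In general, write $H$ as an increasing union of finitely generated subgroups $H_i$. Let $\widehat H_i\supseteq H_i$ be the elementwise stabilizer of the nonempty collection of $H_i$-invariant one-edge free splittings. By a theorem of Guirardel and Horbez \cite{GH}, strict chains of elementwise stabilizers of collections of free splittings have bounded length. So the increasing sequence $\widehat H_i$ stabilizes, and $H\subseteq\widehat H_i$ for large $i$. A flip of the edge would act nontrivially on homology modulo $3$.
\end{proof}

Applying this repeatedly to the vertex groups, until they are cyclic, gives a \emph{hierarchy} for $H$. Suppose that an edge $\eps$ of the hierarchy splits a factor $C'$, and let $v$ be an endpoint of $\eps$. The restriction of each $\phi\in H$ to $C'$ has a unique representative fixing $\eps$. Restricting that representative to $G_v$ gives a homomorphism $\lambda:H\to\Aut(G_v)$. We call the two homomorphisms obtained in this way the \emph{ends} of $\eps$.

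\subsection{Fixed subgroups}\label{sec:defect}

Put $\bar r(G)=\max(\rk(G)-1,0)$. For $\phi\in\Out(C)$, let
\[ r(\phi)=\sum_\Phi\bar r(\Fix(\Phi))\qquad\text{and}\qquad \nu(\phi)=\bar r(C)-r(\phi),\]
where $\Phi$ runs over the representatives of $\phi$ up to conjugation by inner automorphisms. We call $\nu(\phi)$ the \emph{defect}. It is a conjugacy invariant. The quantity $r$ is one term of the index of \cite{GJLL}; see also \cite{CT}.

Suppose that $\phi$ preserves a nontrivial free splitting $T$ and acts trivially on $T/C$. A representative $\Phi$ that is loxodromic on $T$ has cyclic fixed subgroup, since $\Fix(\Phi)$ preserves its axis. If $\Phi$ is elliptic, then $\Fix(\Phi)$ acts on the fixed subtree $T^\Phi$. Taking the quotient for one $\Phi$ in each class gives a disconnected graph of groups $\mathbb{G}(\phi)$ with trivial edge groups. Its vertices are the $C$-orbits of pairs $(\Phi,v)$ with $\Phi v=v$, with groups $\Fix(\Phi)\cap G_v$. Each edge of $T$ is fixed by exactly one representative, so the edges of $\mathbb{G}(\phi)$ correspond to those of $T/C$. Then $r(\phi)$ is the sum of $\bar r(\pi_1)$ over the components of $\mathbb{G}(\phi)$.

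\begin{lemma}\label{lemma:formula}
Let $H$ be a Kolchin subgroup with a chosen hierarchy, and let $\phi\in H$. Then $\nu(\phi)$ is the number of edges of the hierarchy that have an end $\lambda$ with $\Fix(\lambda(\phi))=1$.
\end{lemma}

\begin{proof}
This is clear if $C$ is cyclic. Otherwise let $T$ be the first splitting of the hierarchy, so that $\bar r(C)=1+\sum_v\bar r(G_v)$, with $v$ running over $T/C$. The vertices of $\mathbb{G}(\phi)$ contribute $\sum_v r(\phi|_{G_v})$ to $r(\phi)$. Adding the single edge increases this by $1$ if the groups at both of its endpoints are nontrivial, and by $0$ otherwise. We conclude by induction.
\end{proof}

\begin{lemma}\label{lemma:end}
Let $H\subseteq\Aut(C)$ have Kolchin image in $\Out(C)$. Let $\Phi$ be a central element of $H$ with $\Fix(\Phi)=1$. Then every $\Psi\in[H,H]$ satisfies $\Fix(\Psi)\ne 1$ and $\Fix(\Phi\Psi)=1$.
\end{lemma}

\begin{proof}
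We use induction on the rank. If $C$ is cyclic, then $H$ is trivial and there is no such $\Phi$. Otherwise $H$ acts on a splitting $T$ given by Proposition~\ref{prop:kolchin}.

Suppose that $\Phi$ is loxodromic, with axis $\ell$. Then $H$ translates $\ell$, so $\Psi$ fixes $\ell$ pointwise. If $\eps$ and $a\eps$ are two edges of $\ell$, with $a\in C$, it follows that $\Psi(a)=a$. Thus $\Fix(\Psi)\neq 1$. Any $z\in\Fix(\Phi\Psi)$ preserves the axis $\ell$ of $\Phi\Psi$. So it is fixed by $\Psi$, hence by $\Phi$, and $z=1$.

Suppose that $\Phi$ is elliptic. As $\Fix(\Phi)=1$, the subtree $T^\Phi$ has at most one edge, so $H$ fixes it pointwise. For each vertex $v\in T^\Phi$, induction gives $\Fix(\Psi)\cap G_v\neq 1$ and $\Fix(\Phi\Psi)\cap G_v=1$. Hence $\Phi\Psi$ fixes at most one edge in each $G_v$-orbit of edges at $v$. Now $\Phi$ commutes with $\Phi\Psi$ and preserves each of these orbits, so $\Phi$ fixes these edges too. This shows that $T^{\Phi\Psi}=T^\Phi$. Therefore $\Fix(\Phi\Psi)$ fixes a vertex of $T^\Phi$, and it is trivial.
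\end{proof}

\begin{lemma}\label{lemma:defect}
Let $\rho_1,\dots,\rho_r:K\to\Out(C)$ be homomorphisms whose images pairwise commute and generate a Kolchin subgroup. Let $w\in[K,K]$, $\phi_i=\rho_i(w)$ and $\phi=\phi_1\cdots\phi_r$. Then $\nu(\phi)\ge\nu(\phi_i)$ for all $i$, and $2\nu(\phi)\ge\sum_i\nu(\phi_i)$.
\end{lemma}

\begin{proof}
Choose a hierarchy, and let $\lambda$ be an end with $\Fix(\lambda(\phi_i))=1$. Apply Lemma~\ref{lemma:end} to the group generated by $\lambda(\phi_i)$ and the $\lambda\rho_j(K)$ with $j\neq i$. We get $\Fix(\lambda(\phi))=1$, and $\Fix(\lambda(\phi_j))\neq 1$ for $j\neq i$. As each edge has two ends, Lemma~\ref{lemma:formula} gives both inequalities.
\end{proof}

\section{Twist trees}\label{sec:trees}

\emph{We attach a canonical free splitting to a group that acts by twists, and we give a criterion for a direct product to act in this way.}

\subsection{Definition and uniqueness}

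Let $\rk(C)\ge 2$, and let $\rho:P\to\Out(C)$ be a homomorphism. A \emph{lift} of $\rho$ is a homomorphism $P\to\Aut(C)$ that projects to $\rho$. The following definition is a way of recording that $\rho(P)$ lies in the group of twists of a free splitting, in the sense of \cite{Lev1}.

\begin{de}
A \emph{weak twist tree} for $\rho$ is a free splitting $T$ of $C$ with an invariant orientation, together with a lift $\sigma_v$ for each vertex $v$ and a homomorphism $\tau_\eps:P\to G_{\eps^+}$ for each edge $\eps$ with tail $\eps^-$ and head $\eps^+$, such that for all $a\in C$ and $w\in P$,
\[ \sigma_{av}(w)=\ad_a\,\sigma_v(w)\,\ad_a^{-1}\qquad\text{and}\qquad\sigma_{\eps^-}(w)=\ad_{\tau_\eps(w)}\,\sigma_{\eps^+}(w).\]
The $\tau_\eps$ are the \emph{twistors}. We call $T$ a \emph{twist tree} if they have nonabelian images and are pairwise distinct. We write $A(\eps)$ for the half-space on the tail side of $\eps$.
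\end{de}

The first condition implies that $\sigma_v(P)$ fixes $G_v$ pointwise. The group $\widetilde P$ of pairs $(\Phi,w)\in\Aut(C)\times P$ with $[\Phi]=\rho(w)$ acts on $T$, extending the action of $C$. In this action $\sigma_v(P)$ fixes $v$, and $\sigma_{\eps^-}(P)$ is the stabilizer of $\eps$.

In a twist tree, every head has infinite valence. So an edge $\eps$ is determined by $A(\eps)$. Likewise, if $A(\eps)$ and $A(\eps')$ are complementary, then $\eps$ and $\eps'$ have a common tail, of valence two.

\begin{lemma}\label{lemma:unique}
A homomorphism $\rho$ has at most one twist tree. If it has one, then $\nu(\rho(w))=0$ for all $w\in P$.
\end{lemma}

\begin{proof}
Let $T$ be a twist tree. Since the twistors are nontrivial and distinct, the subtree fixed by $\sigma_v(P)$ consists of $v$ and the edges with tail $v$. In particular, distinct vertices have distinct lifts.

Next, let $\sigma$ be a lift that fixes a nonabelian subgroup $G\subseteq C$ pointwise. If $G$ contained a loxodromic element, it would contain two with different axes, and $\sigma(P)$ would fix these axes pointwise. But a lift that fixes an edge $\eps$ equals $\sigma_{\eps^-}$, whose fixed subtree is bounded. So $G$ fixes a unique vertex $v$. Then $\sigma(w)=\ad_a\sigma_v(w)$ with $a$ centralizing $G$, and therefore $\sigma=\sigma_v$.

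Now let $\tau:P\to G_v$ have nonabelian image, and consider the lift $\sigma'(w)=\ad_{\tau(w)}\sigma_v(w)$. Let $Q\subseteq\partial C$ be a closed $\sigma'(P)$-invariant set that misses the limit set of $\tau(P)$. Then $Q$ misses $\partial G_v$, on which $\sigma'$ acts as $\tau$. Let $\eps$ be an edge at $v$, and let $H_\eps$ be the half-space beyond $\eps$ as seen from $v$. Put $\tau'=\tau_\eps$ if $v=\eps^+$, and $\tau'=1$ otherwise. Then
\[\sigma'(w^n)H_\eps=\tau(w)^n\tau'(w)^{-n}H_\eps .\]
If $\tau'\neq\tau$, choose $w$ with $\tau(w)\neq 1$ and $\tau(w)\neq\tau'(w)$. This is possible because a group is not the union of two proper subgroups. The displayed sets then converge to an endpoint of $\tau(w)$, so $Q$ misses $H_\eps$. If $\tau'=\tau$, then $H_\eps=A(\eps)$ is invariant.

Thus a homomorphism $\tau:P\to C$ with nonabelian image is a twistor if and only if some lift $\sigma$ fixes $\tau(P)$ pointwise and the lift $\ad_\tau\sigma$ admits a nonempty set $Q$ as above. In that case $\sigma$ and $\ad_\tau\sigma$ are the lifts at the head and the tail, and the half-space is the largest such $Q$. This describes $T$ in terms of $\rho$ alone.

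For the last assertion, we may assume that $T$ is not a point. The vertices of $\mathbb{G}(\rho(w))$ above $v$ are given by the automorphisms $\ad_a\sigma_v(w)$ with $a\in G_v$. The corresponding group is $G_v$ if $a=1$, and is infinite cyclic otherwise. Every edge has an endpoint above a head, and a vertex with trivial group is not isolated. So every component has nontrivial fundamental group. Hence $r(\rho(w))$ is the number of edges of $T/C$ plus $\sum_{v\in T/C}(\rk(G_v)-1)$, which is $\rk(C)-1$.
\end{proof}

By uniqueness, twist trees are natural. If $\Psi\in\Aut(C)$, then the conjugate of $\rho$ by $[\Psi]$ has twistors $\Psi\circ\tau_\eps$ and half-spaces $\Psi(A(\eps))$.

\begin{lemma}\label{lemma:restriction}
Let $T$ be a weak twist tree for $\rho$. Let $\alpha:P'\to P$ be a homomorphism such that each $\tau_\eps\alpha$ is trivial or has nonabelian image. Then $\rho\alpha$ has a twist tree, whose twistors are the nontrivial $\tau_\eps\alpha$. The half-space of a twistor $\tau$ is the disjoint union of the $A(\eps)$ with $\tau_\eps\alpha=\tau$.
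\end{lemma}

\begin{proof}
For a nontrivial $\tau$, the edges with $\tau_\eps\alpha=\tau$ have a common head $v$, and they lie in distinct orbits. Detach them from $v$ and attach them to a new vertex $v_\tau$ with lift $\ad_\tau(\sigma_v\alpha)$. Add a new edge from $v_\tau$ to $v$, with twistor $\tau$. Do this for all $\tau$. Every old edge now joins two vertices with the same lift. Collapse all the old edges.
\end{proof}

The hypothesis always holds when $P'$ is the commutator subgroup of a subgroup of $P$.

\subsection{Direct products with no defect have twist trees.}

\begin{lemma}\label{lemma:elliptic}
Let $P=K_1\times\dots\times K_r$, and let $T$ be a twist tree for $\rho:P\to\Out(C)$. Let $\lambda$ be a lift such that $\Fix(\lambda(w))\neq 1$ whenever $w$ lies in one of the $K_j$. Then $\lambda(P)$ fixes a vertex of $T$.
\end{lemma}

\begin{proof}
Let $P$ act on $T$ through $\lambda$. Call \emph{turn} a pair $(\eps,\eps')$ of distinct edges at the vertex $\eps^+$. Its \emph{equalizer} is the subgroup $E\subseteq P$ on which the lifts at the tails of $\eps$ and $\eps'$ agree. It equals $\{\tau_\eps=\tau_{\eps'}\}$ or $\ker\tau_\eps$, so it is a proper subgroup, closed under taking roots. It contains $w$ as soon as some element of $\widetilde P$ above $w$ fixes both edges.

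Suppose that some $g\in K_j$ is loxodromic. Choose a turn in its axis $\ell$, with equalizer $E$. We will show that $E=P$, which is a contradiction.

First, $E$ contains every loxodromic $g'\in K_j$ whose axis contains the turn. Indeed, a nontrivial $z\in\Fix(\lambda(g'))$ translates this axis. So some $\lambda(g')^p\ad_z^q$ with $p\neq 0$ fixes it pointwise, and $g'^p\in E$. In particular $g\in E$.

Let $g^+$ and $g^-$ be the attracting and repelling ends of $g$, and let $h\in K_j$. If $hg^+\neq g^-$, then for large $n$ the element $g^nhg^n$ is loxodromic and its axis contains the turn. So $h\in E$. If $hg^+=g^-$, then $h^2g^+\neq g^-$, so $h^2\in E$ and again $h\in E$. Finally, an element $h$ of another factor commutes with $g$. So some $h^pg^q$ with $p\neq 0$ fixes $\ell$ pointwise, and $h\in E$. Thus $E=P$.

Hence all elements of the factors are elliptic, and so are their products, as the factors commute. If $P$ fixed no vertex, then each finitely generated subgroup would fix a ray, and would lie in the equalizer of a turn. But there is a finitely generated subgroup on which the twistors are nontrivial and pairwise distinct. To find it, first make the images nonabelian for the finitely many orbits of edges. For each pair of orbit representatives, at most one $a\in C$ can then conjugate one twistor to the other. Add finitely many elements to remove these coincidences.
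\end{proof}

\begin{prop}\label{prop:existence}
Let $P=K_1\times\dots\times K_r$ and $n=\rk(C)\geq 2$. Let $\rho:P\to\Out(C)$ have Kolchin image, and assume that $\nu(\rho(w))=0$ whenever $w$ lies in one of the $K_j$. Then the restriction of $\rho$ to $P^{(n)}$ has a twist tree.
\end{prop}

\begin{proof}
We use induction on $n$. Let $S$ be an invariant one-edge splitting, given by Proposition~\ref{prop:kolchin}, and let $P'=P^{(n-1)}=\prod_j K_j^{(n-1)}$. By Lemma~\ref{lemma:formula}, the hypothesis passes to the vertex groups of $S$. By the same lemma, each end $\lambda$ of the edge of $S$ satisfies $\Fix(\lambda(\rho(w)))\neq 1$ for $w\in K_j$.

If $G_v$ is noncyclic, induction gives a twist tree $T_v$ for $P'\to\Out(G_v)$. Its lifts extend uniquely to lifts of $\rho|_{P'}$ that preserve $G_v$. If $G_v$ is cyclic, let $T_v$ be a point, with the lift that fixes some edge at $v$. For each edge $\eps$ of $S$, let $\sigma_\eps$ be the lift that fixes $\eps$. By Lemma~\ref{lemma:elliptic}, if $v$ is an endpoint of $\eps$, then $\sigma_\eps(P')$ fixes a vertex $v'$ of $T_v$. So $\sigma_\eps=\ad_\tau\sigma_{v'}$ for a homomorphism $\tau:P'\to G_{v'}$.

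Blow up each $v$ to $T_v$ equivariantly, attaching $\eps$ at $v'$. Subdivide $\eps$, give its midpoint the lift $\sigma_\eps$, and orient both halves away from the midpoint. This is a weak twist tree for $\rho|_{P'}$. Now apply Lemma~\ref{lemma:restriction} to $[P',P']$.
\end{proof}

\section{Twists are sent to multitwists}\label{sec:twists}

\emph{We show that the images of sufficiently deep groups of twists have twist trees, and that their twistors depend only on the free factor by which one twists.}

\medskip

From now on $k$, $N$, $M$ and $\Gamma$ are as in Theorem~\ref{theo:main}, and $f:\Gamma\to\Out(F_M)$ is a homomorphism whose kernel contains no twist.

\subsection{Frames}

A free factor $B\subseteq F_N$ is \emph{admissible} if its rank and corank are both at least $k$. A \emph{frame} at $B$ is a set $X$ made of the elements of a basis of a complementary free factor and their inverses. Thus $|X|\ge 4$. For $I\subseteq X$ and $w\in B$, let $D^X_{I,w}$ be the automorphism that is the identity on $B$ and acts on $X$ by
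\[ s\mapsto w^{-\mathbf{1}_I(s)}\,s\,w^{\mathbf{1}_I(s^{-1})}.\]
It depends homomorphically on $w$. For $I=\{s\}$ and $w\neq 1$, it represents a twist. The automorphisms $D^X_{s,w}$ and $D^X_{s',w'}$ commute for $s\neq s'$, and $D^X_{I,w}=\prod_{s\in I}D^X_{s,w}$.

Let $t\in X$, and let $c$ be an element of $B$ or of $X\setminus\{t^{\pm1}\}$. We write $X'=X[t\to ct]$ for the frame obtained by replacing $t^{\pm1}$ with $(ct)^{\pm1}$. Any two frames at $B$ are related by a sequence of such moves; this is the relative form of Nielsen's theorem \cite{FR}. Evaluating on a basis gives the following identities:
\begin{align}
D^{X'}_{(ct)^{-1},w}&=D^X_{t^{-1},w},\label{R1}\\
D^{X'}_{bt,w}&=D^X_{t,\,b^{-1}wb}&&\text{if } c=b\in B,\label{R2}\\
D^{X'}_{\{x,xt\},w}&=D^X_{x,w}&&\text{if } c=x\in X,\label{R3}\\
D^{X'}_{xt,w}&=D^{X\setminus\{x^{\pm1}\}}_{t,\,x^{-1}wx}&&\text{if } c=x\in X.\label{R4}
\end{align}
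In \eqref{R4}, the set $X\setminus\{x^{\pm1}\}$ is viewed as a frame at $B\ast\langle x\rangle$. For $s\in X$, we also have
\begin{equation}\label{R5}
D^X_{s,w}=D^{sXs^{-1}}_{I,w},\qquad\text{where } I=sXs^{-1}\setminus\{s^{-1}\}.
\end{equation}

\subsection{Small subgroups}

Let $B$ be admissible. For a finite nonempty set $\calx$ of frames at $B$, put
\[K_\calx=\{w\in B : [D^X_{s,w}]\in\Gamma\text{ for all }X\in\calx,\ s\in X\}.\]
A \emph{small subgroup} of $B$ is a subgroup of the form $(K_\calx^n)^{(m)}$, with $n\geq 1$ and $m\geq 0$. As $\Gamma$ is $k$-twisting, $K_\calx$ contains a power of every $B$-conjugate of some nontrivial element. So every small subgroup is nonabelian, with limit set $\partial B$.

The intersection of two small subgroups contains a small subgroup. By \eqref{R2}, so does every conjugate of a small subgroup by an element of $B$. A statement holds \emph{for $L$ small enough} if it holds for all small subgroups $L$ contained in some given one. We identify two homomorphisms if they agree on a small subgroup. For $I\subseteq X$, we study
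\[\rho^X_I:w\mapsto f([D^X_{I,w}]).\]

Suppose that a homomorphism defined on a small subgroup $L$ has a twist tree. For small $L'\subseteq L$, Lemma~\ref{lemma:restriction} gives a twist tree on $[L',L']$ with at most as many orbits of edges. Once this number is minimal, the twistors stay nonabelian and distinct on all smaller small subgroups. So a single tree is the twist tree for all $L$ small enough, and we call it \emph{the} twist tree. The same applies to products of small subgroups.

\subsection{Sliding along the Cayley tree}

Fix a frame $X$ at $B$, and let $F=\langle X\rangle$. Write $e=(g,s)$ for the oriented edge from $g$ to $gs$ in the Cayley tree of $(F,X)$, and $U_X(e)\subseteq\partial F$ for the set of ends beyond it. The \emph{successors} of $e$ are the edges $(gs,s')$ with $s'\neq s^{-1}$. There are at least three of them. Put
\[\rho_e=\rho^{gXg^{-1}}_{gsg^{-1}}.\]
For $u\in F$, let $c_u$ be the automorphism that is the identity on $B$ and is $\ad_u$ on $F$. If $Y$ is a frame at $F$ that generates $B$, then $[c_u]=[D^Y_{Y,u}]$. So $[c_u]\in\Gamma$ for all $u$ in a small enough subgroup of $F$.

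\begin{lemma}\label{lemma:slide}
\begin{enumerate}
\item The homomorphisms $\rho_{e'}$, for $e'$ a successor of $e$, have pairwise commuting images, and their product is $\rho_e$.
\item If $[c_u]\in\Gamma$, then $\rho_{ue}$ is the conjugate of $\rho_e$ by $f([c_u])$.
\item For any two oriented edges $e,e'$, there is $u\in F$ with $[c_u]\in\Gamma$ such that $ue'$ is reached from $e$ by a finite chain of successors.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is \eqref{R5}. The second holds because $c_u$ fixes $B$ pointwise and sends $gXg^{-1}$ to $ugX(ug)^{-1}$. For the third, choose $u$ in a small enough subgroup of $F$ with $u^{+\infty}\in U_X(e)$ and $u^{-\infty}\notin U_X(e')$. After replacing $u$ by a power, we have $uU_X(e')\subsetneq U_X(e)$.
\end{proof}

Consequently, if $c(e)$ is a conjugacy invariant of $\rho_e$ which does not increase from an edge to its successors, then $c(e)\ge c(e')$ for all $e$ and $e'$. Each such inequality involves only finitely many frames.

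\begin{prop}\label{prop:multitwist}
For $L$ small enough, the homomorphism
\[L^X\to\Out(F_M),\qquad (w_s)_{s\in X}\mapsto\prod_{s\in X}\rho^X_s(w_s),\]
has Kolchin image and has a twist tree $T_X$.
\end{prop}

\begin{proof}
Fix an edge $e_0$, and put $c(e)=|\Lam(\rho_e(w))|$. For any finite set of edges $e$, and $w$ in a small enough subgroup, Lemma~\ref{lemma:laminations}(2) gives $c(e)\ge\sum c(e')$, the sum being over the successors of $e$. By the remark above, for $w$ in a small enough subgroup we have $c(e')\ge c(e_0)$ for every successor $e'$ of $e_0$. Thus $c(e_0)\ge 3c(e_0)$, and $\rho_{e_0}(w)$ is polynomially growing.

This applies to every frame. The image of a small enough subgroup also acts trivially on homology modulo $3$. By Lemma~\ref{lemma:laminations}(1), the image of $L^X$ is therefore Kolchin, for each frame $X$ and $L$ small enough.

Now put $c(e)=\nu(\rho_e(w))$. For any finite set of edges $e$, and $w$ in a small enough subgroup, Lemma~\ref{lemma:defect} gives $c(e)\ge c(e')$ for each successor $e'$, and $2c(e)\geq\sum c(e')$. As before, we get $2c(e_0)\ge 3c(e_0)$, so $c(e_0)=0$. We conclude with Proposition~\ref{prop:existence}.
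\end{proof}

\subsection{Sheets}

A homomorphism from a direct product to a free group, with nonabelian image, is nontrivial on only one factor. So each edge of $T_X$ is labelled by a pair $(s,\tau)$, where $s\in X$ and $\tau:L\to F_M$. Apply Lemma~\ref{lemma:restriction} to the diagonal embedding of $L$ in the coordinates $I$. It shows that $\rho_I^X$ has a twist tree, and that its set of twistors is
\[Z(\rho^X_I)=\bigcup_{s\in I}Z(\rho^X_s).\]

\begin{prop}\label{prop:sheets}
The set $Z(\rho^X_I)$ is the same for all frames $X$ at $B$ and all nonempty $I\subseteq X$. It is nonempty, and it is invariant under precomposition by $\ad_b$ for $b\in B$.
\end{prop}

\begin{proof}
The set $Z(\rho_e)$ is the union of the sets $Z(\rho_{e'})$ over the successors $e'$ of $e$. Its number of $F_M$-orbits is a conjugacy invariant, so it is independent of $e$ by Lemma~\ref{lemma:slide}. Hence $Z(\rho_e)=Z(\rho_{e'})$ for each successor. Any two edges $(1,s)$ and $(1,s')$ are successors of a common edge. So $Z(\rho_I^X)$ does not depend on $I$. By \eqref{R1}, it does not depend on $X$ either. The invariance follows from \eqref{R2}. If the set were empty, then $\rho_s^X$ would be trivial on a small subgroup, and $\ker f$ would contain a twist.
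\end{proof}

We denote this set by $Z(B)$, and we call its elements \emph{sheets}. The group $F_M$ acts on $Z(B)$ on the left by $a\tau=\ad_a\circ\tau$. This action is free, with a finite number $d(B)$ of orbits. It commutes with the right action of $B$ given by $\tau b=\tau\circ\ad_b$.

The edges of $T_X$ are indexed by $X\times Z(B)$. The head of $(s,\tau)$ is the vertex fixed by the image of $\tau$, and we call it the \emph{head of $\tau$}. Writing $A_X(I,\tau)$ for the half-space of $\tau$ in the twist tree of $\rho_I^X$, we have
\begin{equation}\label{eq:additive}
A_X(I,\tau)=\bigsqcup_{s\in I}A_X(s,\tau),
\end{equation}
and $A_X(s,\tau)$ is also the half-space of the edge $(s,\tau)$ of $T_X$.

\section{Gluing the sheets}\label{sec:gluing}

\emph{We extend the action of $B$ on $Z(B)$ to an action of $F_N$, and we show that the edges of $T_X$ fit together as they would in a cover.}

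\subsection{The two sides of a separating splitting match.}

Let $F_N=B\ast F$, with $B$ admissible. Let $X$ be a frame at $B$ generating $F$, and $Y$ a frame at $F$ generating $B$. The homomorphisms $\rho_B=\rho^X_X$ and $\rho_F=\rho^Y_Y$ depend only on the pair $(B,F)$. Their images commute, and $\rho_F(u)=f([c_u])$.

\begin{prop}\label{prop:pairing}
\begin{enumerate}
\item The twist trees of $\rho_B$ and $\rho_F$ are the same tree, with opposite orientations. This gives an $F_M$-equivariant bijection $\tau\mapsto\tau^*$ from $Z(B)$ to $Z(F)$.
\item Every sheet is injective on a small enough subgroup.
\item Let $F$ act on $Z(B)$ by $(\tau g)^*=\tau^*g$. Let $X$ be any frame generating $F$, and let $\tau\in Z(B)$, $g\in F$ and $s\in X$. Then for all $u\neq 1$ in a small enough subgroup of $F$,
\[\tau^*(u)^{+\infty}\in A_X(s,\tau g)\iff u^{+\infty}\in U_X(g,s).\]
\end{enumerate}
\end{prop}

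\begin{proof}
Let $L\subseteq B$ and $L'\subseteq F$ be small enough. The image of $\rho_B\times\rho_F$ on $L\times L'$ is Kolchin, by Proposition~\ref{prop:multitwist} and Lemma~\ref{lemma:laminations}(1). Both factors have zero defect, by Lemma~\ref{lemma:unique}. So Proposition~\ref{prop:existence} gives a twist tree $T$, after shrinking $L$ and $L'$. Each twistor of $T$ is nontrivial on only one factor. The edges of $T$ are thus \emph{$B$-edges}, indexed by $Z(B)$, and \emph{$F$-edges}, indexed by $Z(F)$.

Let $\eps$ be the $B$-edge of a sheet $\tau$. Let $y$ be its tail, and let $A=A(\eps)=A_X(X,\tau)$. For an oriented edge $e$ of the Cayley tree of $(F,X)$, let $A_e$ be the half-space of $\tau$ for $\rho_e$. By \eqref{eq:additive}, the sets $A_e$ for the edges $e$ leaving a given vertex partition $A$. By Lemma~\ref{lemma:slide}(1) and \eqref{eq:additive}, the set $A_e$ is partitioned by the sets $A_{e'}$ of the successors of $e$. So there is a continuous map
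\[\pi:A\to\partial F\qquad\text{with}\qquad\pi^{-1}(U_X(e))=A_e\ \text{ for all }e.\]
For $u\in L'$, let $\Theta_u=\sigma_y(1,u)$. This automorphism represents $f([c_u])$. As the twistor of $\eps$ is trivial on $L'$, it fixes $G_{\eps^+}$ pointwise, so $\Theta_u\circ\tau=\tau$. By naturality and Lemma~\ref{lemma:slide}(2), we get $\Theta_u(A_e)=A_{ue}$. In other words,
\begin{equation}\label{eq:equivariant}
\pi(\Theta_u\xi)=u\,\pi(\xi)\qquad\text{for all }\xi\in A.
\end{equation}

Since $L'$ fixes no point of $\partial F$, the $\Theta_u$ have no common fixed point in $A$. They fix $\partial G_y\subseteq A$, so $G_y=1$. Hence $y$ is the tail of all its edges. If $\eps'\neq\eps$ were another $B$-edge at $y$, then the $\Theta_u$ would fix the nonempty set $\partial G_{\eps'^+}\subseteq A$. So $\eps$ is the only $B$-edge at $y$. By minimality there is an $F$-edge at $y$. By the symmetric argument, there is only one.

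Thus $T$ is the subdivision of a tree in which each edge is made of a $B$-edge $\tau$ and an $F$-edge $\tau^*$ with a common tail. Collapsing one half or the other of each edge proves (1).

Let $G$ be the stabilizer of the head of $\tau^*$. Then $\partial G\subseteq A$, and $\Theta_u$ acts on $\partial G$ as $\tau^*(u)$. By \eqref{eq:equivariant}, the kernel of $\tau^*$ fixes a point of $\partial F$. Being normal in $L'$, it is trivial. This proves (2) for $F$, and the case of $B$ is symmetric.

Let $1\neq u\in L'$. The set $\pi(\partial G)$ is $L'$-invariant, hence infinite. So we can pick $\xi\in\partial G$ such that $\pi(\xi)$ is not fixed by $u$. Then $\xi$ is not fixed by $\tau^*(u)$. Iterating \eqref{eq:equivariant} gives $\pi(\tau^*(u)^{+\infty})=u^{+\infty}$. This is (3) for $g=1$. For general $g$, apply this to the sheet $\tau g$ and the element $g^{-1}ug$.
\end{proof}

For a fixed $\tau$, we call the points $\tau^*(u)^{+\infty}$ \emph{test points}. A subset $A\subseteq\partial F_M$ has \emph{trace} a clopen set $U\subseteq\partial F$ if, for all $u\neq 1$ in a small enough subgroup, $\tau^*(u)^{+\infty}\in A$ exactly when $u^{+\infty}\in U$. So $A_X(s,\tau g)$ has trace $U_X(g,s)$. A set with nonempty trace contains test points.

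\begin{lemma}\label{lemma:maximal}
A half-space $H$ of $T_X$ that contains $A_X(s,\tau g)$ and has the same trace is equal to it.
\end{lemma}

\begin{proof}
If $H$ is strictly larger, then its complement lies beyond a single edge at the head of $\tau g$. So $H$ contains all but at most one of the sets $A_X(s',\tau g)$ with $s'\neq s$. There are at least three of these, and their traces are nonempty and disjoint from $U_X(g,s)$. This is a contradiction.
\end{proof}

\subsection{Enlarging the free factor}

For the rest of this section, $B$ is admissible and has corank at least $k+1$. Such factors exist because $N>2k$. Let $X$ be a frame at $B$ generating $F$, and let $x\in X$. Put
\[B_0=B\ast\langle x\rangle,\qquad X_0=X\setminus\{x^{\pm1}\},\qquad F_0=\langle X_0\rangle.\]
The factors $B_0$ and $F_0$ are admissible. Every small subgroup of $B_0$ contains a small subgroup of $B$.

\begin{lemma}\label{lemma:enlarge}
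Restriction is a bijection $Z(B_0)\to Z(B)$. For nonempty $I\subseteq X_0$, the homomorphisms $\rho_I^{X_0}$ and $\rho_I^X$ have the same twist tree. For $t\in X_0$, $X'=X[t\to xt]$ and $\tau_0\in Z(B_0)$, we have
\[A_X(t,\tau_0|_B)=A_{X_0}(t,\tau_0)=A_{X'}\bigl(xt,(\tau_0x^{-1})|_B\bigr).\]
\end{lemma}

\begin{proof}
The homomorphism $\rho_I^X$ is a restriction of $\rho_I^{X_0}$, and sheets are injective. So Lemma~\ref{lemma:restriction} shows that restriction maps $Z(B_0)$ onto $Z(B)$, whence $d(B)\le d(B_0)$. In the same way $d(F_0)\le d(F)$. With Proposition~\ref{prop:pairing}, we obtain
\[d(B)\le d(B_0)=d(F_0)\le d(F)=d(B).\]
An equivariant surjection between free $F_M$-sets with the same finite number of orbits is a bijection. So no edges are identified in Lemma~\ref{lemma:restriction}. This gives the equality of the trees and the first displayed equality. The second follows in the same way from \eqref{R4}.
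\end{proof}

\subsection{Opposite half-edges are sent to opposite half-edges.}

\begin{prop}\label{prop:opposite}
Let $x\in X$.
\begin{enumerate}
\item The restriction map $Z(B\ast\langle x\rangle)\to Z(B)$ commutes with the right action of $B\ast\langle x\rangle$.
\item For every $\tau\in Z(B)$, the half-spaces $A_X(x,\tau)$ and $A_X(x^{-1},\tau x)$ are complementary.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t\in X\setminus\{x^{\pm1}\}$ and $X'=X[t\to xt]$. We claim that
\begin{equation}\label{eq:same}
A_{X'}(xt,\tau)=A_X(t,\tau x).
\end{equation}
By Lemma~\ref{lemma:enlarge}, both sets are half-spaces of $T_X$, and both are half-spaces of $T_{X'}$. They have the same trace $U_{X'}(1,xt)=U_X(x,t)$, which is nonempty and proper. Two half-spaces of a tree that meet, and whose complements meet, are nested. So Lemma~\ref{lemma:maximal}, applied in $T_X$ or in $T_{X'}$, proves the claim.

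For $\tau=(\tau_0x^{-1})|_B$, the claim and Lemma~\ref{lemma:enlarge} give $A_X(t,\tau x)=A_X(t,\tau_0|_B)$. Hence $\tau x=\tau_0|_B$. So restriction commutes with $x$. It clearly commutes with $B$, which proves (1).

By \eqref{R3}, \eqref{eq:additive} and \eqref{eq:same},
\begin{equation}\label{eq:split}
A_X(x,\tau)=A_{X'}(x,\tau)\sqcup A_X(t,\tau x).
\end{equation}
Let $X''=X[x^{-1}\to t^{-1}x^{-1}]$. Applying \eqref{eq:split} to this move and to the sheet $\tau xt$ gives
\begin{equation}\label{eq:split2}
A_X(t^{-1},\tau xt)=A_{X''}(t^{-1},\tau xt)\sqcup A_X(x^{-1},\tau x).
\end{equation}
Also $X'=X''[t^{-1}\to(xt)t^{-1}]$. Applying \eqref{eq:same} to this last move gives
\[A_{X'}(x,\tau)=A_{X''}(t^{-1},\tau xt).\]
So the first term on the right of \eqref{eq:split} is disjoint from $A_X(x^{-1},\tau x)$, by \eqref{eq:split2}. The second term is disjoint from it by \eqref{eq:additive}.

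Thus the complement of $A_X(x^{-1},\tau x)$ is a half-space of $T_X$ that contains $A_X(x,\tau)$. Both have trace $U_X(1,x)$, so they are equal by Lemma~\ref{lemma:maximal}.
\end{proof}

Therefore the edges $(s,\tau)$ and $(s^{-1},\tau s)$ of $T_X$ have a common tail, of valence two. After erasing these tails, $T_X$ is a tree with one edge from the head of $\tau$ to the head of $\tau s$ for each such pair.

\section{From sheets to covers}\label{sec:conclusion}

\emph{We build the finite cover, prove Theorem~\ref{theo:main}, and derive the corollaries.}

\subsection{The action of $F_N$}

Let $B$ be a free factor of rank $k$, and let $F$ be a complement. The right actions of $B$ and $F$ on $Z(B)$ define a right action of $F_N=B\ast F$, which commutes with the action of $F_M$.

\begin{prop}\label{prop:action}
This action does not depend on $F$, and it is free and transitive. If $B'$ is another free factor of rank $k$, then there is a bijection $Z(B)\to Z(B')$ that commutes with both $F_M$ and $F_N$.
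\end{prop}

\begin{proof}
\emph{Independence of $F$.} Consider a move $X\to X[t\to ct]$. If $c\in X$, the complement is unchanged. If $c\in B$, the subgroups $B\ast\langle x\rangle$ with $x\in X$ are unchanged. They generate $F_N$, and Proposition~\ref{prop:opposite}(1) describes their actions without reference to $F$.

\emph{Freeness.} The group $B$ acts freely, because sheets are injective and small subgroups have trivial centralizer. Write $g\in F_N\setminus B$ as $b_0s_1b_1\cdots s_nb_n$, with $n\geq 1$, $b_i\in B$, $s_i\in X$, and $b_i\neq 1$ whenever $s_{i+1}=s_i^{-1}$. Sheets in the same $B$-orbit have the same head. So this word defines a path in $T_X$ from the head of $\tau$ to the head of $\tau g$. The path does not backtrack, since $B$ acts freely. Hence $\tau g\neq\tau$.

\emph{Transitivity.} As $T_X$ is connected, it is enough to show that two sheets $\tau,\tau'$ with the same head are in the same orbit. Choose $x\in X$, and let $B_0$, $X_0$, $F_0$ be as in Section~\ref{sec:gluing}. Let $\tau_0,\tau_0'\in Z(B_0)$ extend $\tau,\tau'$. By the construction in Lemma~\ref{lemma:restriction}, the edges $\tau$ and $\tau'$ have the same head in the twist tree of $\rho^X_{X_0}$. By Lemma~\ref{lemma:enlarge}, this is the twist tree of $\rho_{B_0}$ for the decomposition $F_N=B_0\ast F_0$. By Proposition~\ref{prop:pairing}(1), the edges $\tau_0^*$ and $\tau_0'^*$ have the same tail in the twist tree of $\rho_{F_0}$.

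Now $F_0$ has corank $k+1$. So Proposition~\ref{prop:opposite} applies to a frame $Y_0$ at $F_0$ that generates $B_0$. The twist tree of $\rho_{F_0}$ is obtained from $T_{Y_0}$ by Lemma~\ref{lemma:restriction}. In that construction, the old edges join $v_\kappa$ to $v_{\kappa s}$, for $\kappa\in Z(F_0)$ and $s\in Y_0$. So two edges have the same tail exactly when their sheets lie in the same $B_0$-orbit. By the definition of the action of $B_0$ on $Z(F_0)$, we get $\tau_0'\in\tau_0B_0$. Proposition~\ref{prop:opposite}(1) then gives $\tau'\in\tau B_0$.

\emph{Changing $B$.} An elementary Nielsen move on a basis of $F_N$ either preserves the span of the first $k$ elements, or changes it within a free factor of rank $k+1$. So we may assume that $B$ and $B'$ are free factors of a free factor $B_0$ of rank $k+1$. The restriction maps from $Z(B_0)$ give a bijection $Z(B)\to Z(B')$. It commutes with $F_M$, and with $B_0$ by Proposition~\ref{prop:opposite}(1). Let $X_0$ be a frame at $B_0$, and let $t\in X_0$. Identify both sets with $Z(B_0)$. By Lemma~\ref{lemma:enlarge} and Proposition~\ref{prop:opposite}(2), in either case $\tau_0t$ is the sheet $\tau_0'$ for which $A_{X_0}(t^{-1},\tau_0')$ is the complement of $A_{X_0}(t,\tau_0)$. So the bijection also commutes with $t$.
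\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Fix a free factor $B$ of rank $k$ and a sheet $\tau\in Z(B)$. By Proposition~\ref{prop:action}, the formula
\[a\tau=\tau\,\iota(a)\]
defines a homomorphism $\iota:F_M\to F_N$. It is injective because $F_M$ acts freely, and its image has finite index $d(B)$.

Let $\gamma\in\Gamma$, and let $\phi$ and $\psi$ represent $\gamma$ and $f(\gamma)$. We have $\phi D^X_{I,w}\phi^{-1}=D^{\phi X}_{\phi I,\phi(w)}$. So $\phi$ sends small subgroups to small subgroups, and by naturality of twist trees, $\kappa\mapsto\psi\circ\kappa\circ\phi^{-1}$ is a bijection $Z(B)\to Z(\phi B)$ that respects all the above constructions. Compose it with the bijection $Z(\phi B)\to Z(B)$ of Proposition~\ref{prop:action}. We obtain a map $\beta:Z(B)\to Z(B)$ such that
\[\beta(a\kappa g)=\psi(a)\,\beta(\kappa)\,\phi(g)\qquad\text{for all }a\in F_M,\ \kappa\in Z(B),\ g\in F_N.\]
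Write $\beta(\tau)=\tau g$. Applying $\beta$ to $a\tau=\tau\iota(a)$ gives $\tau\,\iota(\psi(a))\,g=\tau\,g\,\phi(\iota(a))$. As $F_N$ acts freely, $\iota\circ\psi=(\ad_g\circ\phi)\circ\iota$. So $f$ is induced by a finite cover.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Twists grow linearly. The twist $x_N\mapsto wx_N$ lies in a given term of the Andreadakis--Johnson filtration as soon as $w$ is deep enough in the lower central series of $\langle x_1,x_2\rangle$, and these terms are normal. So $\Gamma$ and its finite-index subgroups are $2$-twisting. Theorem~\ref{theo:main} gives the first assertion and the divisibility. The converse follows from the virtual embeddings of \cite[Proposition~2.5]{BV2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:normal}]
Let $\phi$ represent the given element, supported on $C$, and choose $c\in C$ with $\phi(c)\neq c$. Let $t$ be an element of a basis of the complement fixed by $\phi$. The commutator of $[\phi]$ with the twist $t\mapsto ct$ is a twist of rank at most $\rk(C)$, and it lies in $\Gamma$. As $\Gamma$ is normal, it is $k$-twisting for $k=\max(2,\rk(C))$, and $N\ge 2k+1$.

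So Theorem~\ref{theo:main} applies to $\Gamma$ and to its finite-index subgroups. For $M=N$, it shows that their injections are conjugations. As $\Gamma$ is normal, it is therefore co-Hopfian, and the maps from $\Out(F_N)$ to $\Aut(\Gamma)$ and $\Comm(\Gamma)$ are onto.

For injectivity, let $\gamma\in\Out(F_N)$ centralize a finite-index subgroup of $\Gamma$. When $f$ is the inclusion, the twist tree of $\rho^X_s$ is the one-edge splitting with stable letter $s$ and vertex group $\langle B,X\setminus\{s^{\pm1}\}\rangle$. By Lemma~\ref{lemma:unique}, the element $\gamma$ preserves it. So $\gamma$ fixes every one-edge nonseparating free splitting. As $\Out(F_N)$ acts faithfully on the set of these splittings \cite{HW}, we have $\gamma=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
Let $f:\Out(F_N)\to\Out(F_M)$ be injective. Let $\iota$ be given by Theorem~\ref{theo:main}, and let $H=\iota(F_M)$, of index $d$. Let $E$ be the group of all $\phi\in\Aut(F_N)$ such that $\phi\circ\iota=\iota\circ\psi$ for some representative $\psi$ of $f([\phi])$. Then $E$ maps onto $\Out(F_N)$. If $\ad_g\in E$, then $\ad_g$ agrees on $H$ with $\ad_h$ for some $h\in H$, so $g=h$. Identifying $F_N$ with $\Inn(F_N)$, we get $E\cap F_N=H$. So $\Aut(F_N)/E$ has $d$ elements, and $\Inn(F_N)$ acts transitively on it.

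Conversely, given such an action on $d$ points, let $E$ be a point stabilizer and let $H=E\cap F_N$. Then $H$ has index $d$ in $F_N$, and $E/H\cong\Out(F_N)$. The map $E/H\to\Out(H)$ is injective, because an automorphism of $F_N$ is determined by its restriction to $H$.

If $d>1$, then the index two subgroup $\mathrm{SAut}(F_N)$, which contains $\Inn(F_N)$, acts nontrivially on $d$ points. By a theorem of Baumeister, Kielak and Pierro \cite[Theorem~3.16]{BKP}, there is $c>1$ such that for all large $N$, any set on which $\mathrm{SAut}(F_N)$ acts nontrivially has at least $c^N$ elements. Hence $M\geq d\ge c^N$.
\end{proof}

\end{document}
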